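\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Non-uniqueness for the Log-KdV Equation]{Non-uniqueness of Smooth Periodic Solutions for the Log-KdV Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniqueness fails in the periodic Cauchy problem for the logarithmic Korteweg-de Vries equation, even for $C^\infty$ data. There are smooth nonnegative data, with one zero per period, from which a continuum of classical solutions emanates. These solutions are bounded in every Sobolev space, are strictly positive for $t>0$, and conserve energy, mass and charge. Such data are dense in the boundary of the positive cone of the energy space. The proof is based on an infinite cascade of four-wave instabilities.
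\end{abstract}

\maketitle

\section{Introduction}

This paper shows that periodic solutions of the logarithmic Korteweg-de Vries (log-KdV) equation
\begin{equation}\label{logkdv}
u_t+u_{xxx}+2(u\log|u|)_x=0
\end{equation}
are not determined by their initial data. The unknown $u(x,t)$ is real. The equation describes long waves in chains of beads with Hertzian contact forces, when the contact exponent is close to one \cite{JP}.

Most of the work on \eqref{logkdv} concerns traveling waves. On the line there are Gaussian solitary waves, whose stability was studied by Carles and Pelinovsky \cite{CP}. Natali, Pastor and Crist\'ofani \cite{NPC} constructed families of periodic waves of one sign and studied their orbital stability in the energy space $H^1_{per}([0,L])$. In both papers the nonlinear stability theorems are stated under the assumption that the Cauchy problem enjoys uniqueness and continuous dependence.

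Let us recall what is known about this problem. The energy, the mass and the charge,
\begin{equation}\label{cons}
\frac12\int\big(u_x^2+u^2-u^2\log u^2\big)\,dx,\qquad \frac12\int u^2\,dx,\qquad \int u\,dx,
\end{equation}
are formally conserved, and a compactness argument gives a global weak solution for every datum of finite energy \cite{CP,NPC}. The same papers obtain uniqueness among solutions such that
\begin{equation}\label{logcond}
\pa_x\log|u|\in L^\infty_{x,t},
\end{equation}
a condition which forbids zeros. Lower bounds on the data are also required in the local theory for KdV equations with low powers \cite{LMP,FRRSY}. Whether \eqref{logcond} can be removed was left open. Two neighboring results suggest that it can. The logarithmic Schr\"odinger equation has the same energy and is well posed with no such condition \cite{CH}. Periodic KdV equations with polynomial flux are locally well posed well below $H^1$ \cite{CKSTT}.

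Our main result, Theorem \ref{main} below, gives the opposite answer. Arbitrarily close in $H^1$ to any periodic function whose minimum is zero, we find a $C^\infty$ datum with a continuum of classical solutions. They are bounded in all Sobolev spaces, positive for $t>0$, and conserve the quantities \eqref{cons}. Hence uniqueness cannot be restored by Sobolev regularity, by a sign condition, or by the conservation laws. In contrast, a smooth solution is unique among all weak solutions as long as it is positive (Proposition \ref{ws}).

Non-uniqueness is known for weak solutions of very low regularity of Schr\"odinger and KdV equations \cite{Christ,GMPR}. There it comes from the roughness of the solutions. Here it comes from the symmetry $u\mapsto\lambda u(x-2t\log\lambda,t)$, by which a wave of amplitude $\ve h$ on a level $h$ is equally nonlinear for all $h>0$.

The construction has two main ingredients. The first is a sequence of positive solutions with nested wells at $x=0$. The $k$-th well has width $w_k$, its bottom is at a very low level $h_k$, and it fills in a time close to $w_k^3$. The second is a packet of four waves of frequency $N_k\gg w_k^{-4}$. While the $k$-th well is open, two of these waves amplify the other two by a large power of $N_k$. We call the amplified component the \emph{signal}. The packet also gives an impulse to the lower frequencies, and a part of this impulse is proportional to the square of the signal. That part seeds the signal of the $(k-1)$-th packet. In this way a perturbation entering at $k=\infty$ reaches $k=1$ in finite time.

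Cascades from high to low frequencies are a familiar source of non-uniqueness, see \cite{Christ,CoP}. The schemes closest to ours are in two recent preprints on fluids. Hou, Qin, Song and Zhang \cite{HQSZ} use finite cascades of instabilities, with a transfer between scales that is measured by adjoint solutions. Choi \cite{Choi} selects the unstable variables at each scale by a topological argument. We use no result from these works. Four-wave resonances made possible by an inhomogeneous medium are known in optics as quasi-phase matching \cite{Mussot}. On the technical side we borrow Kato's smoothing multiplier \cite{Kato}, corrected energies as in \cite{Kwon}, and integration by parts in time as in \cite{BIT}.

The plan is the following. Section 2 contains the statements and the notation. The wells are built in Section 3, and a packet in a well is studied in Section 4. In Section 5 we couple consecutive wells and prove the main theorem.

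\section{Well-Posedness and Ill-Posedness Results}

Fix a period $L>0$. A \emph{weak solution} is a distributional solution of \eqref{logkdv} which is bounded in time with values in $H^1_{per}$.

\begin{theorem}\label{main}
Let $u_*\in H^1_{per}([0,L])$ satisfy $\min u_*=0$. Every $H^1$-neighborhood of $u_*$ contains a $C^\infty$ function $u_0\ge0$, with exactly one zero per period, which has the following property. There are $T_*>0$ and classical solutions $u^\alpha$, $\alpha\in[0,1]$, of \eqref{logkdv} on $[0,T_*]$ such that
\begin{itemize}
\item[(i)] $u^\alpha(0)=u_0$ and $u^\alpha\in C([0,T_*];H^j_{per})$ for every $j$;
\item[(ii)] $u^\alpha$ is smooth and strictly positive for $t>0$, and it conserves \eqref{cons};
\item[(iii)] for each $t\in(0,T_*]$, the functions $u^\alpha(t)$ are pairwise distinct.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
There is a strictly positive datum in $H^1_{per}([0,L])$ with a continuum of global weak solutions.
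\end{corollary}

We use two known facts. First, every datum in $H^1_{per}$ has a weak solution on $\R$ whose mass and energy never exceed their initial values \cite[Theorem 2.1]{NPC}. This is needed only for the corollary. Second, the classical energy method (see \cite{Kato}) applies to positive solutions, since the flux is smooth on $(0,\infty)$. Thus a smooth positive datum has a smooth local solution, which depends smoothly on the datum. It continues, with control of all Sobolev norms, as long as it is bounded in $C^1$ and bounded away from zero.

After a rescaling we work on $\T=\R/2\pi\mathbb Z$, identified with $[-\pi,\pi]$, with the equation
\begin{equation}\label{eq}
u_t+u_{xxx}+f(u)_x=0,\qquad f(u)=\kappa u\log|u|,\quad \kappa>0.
\end{equation}
The following is a one-sided version of the uniqueness criterion of \cite{CP}.

\begin{proposition}\label{ws}
If $u$ is a smooth positive solution and $\tilde u$ is a weak solution, then
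\[
\Big|\frac d{dt}\|\tilde u-u\|_2^2\Big|\le C\kappa\,\|u_x/u\|_\infty\|\tilde u-u\|_2^2 .
\]
\end{proposition}
\begin{proof}
Let $Y=\tilde u-u$. Since $Y\in L^\infty H^1$, a Fourier truncation justifies the identity
\[
\frac12\frac d{dt}\int Y^2=\int Y_x\big(f(u+Y)-f(u)\big)=-\int u_x\big(f(u+Y)-f(u)-f'(u)Y\big).
\]
The last bracket is $\kappa u\Psi(Y/u)$, where $\Psi(y)=(1+y)\log|1+y|-y=O(y^2)$ on $\R$.
\end{proof}

\subsection{Notation and scales}
By translation and approximation we may assume that $u_*$ is smooth, equals $x^4$ near $0$, and is positive for $x\ne0$. We write $\av\cdot$ for the mean over $\T$, $\|\cdot\|_p$ for the $L^p$ norm in $x$, $S(t)=e^{-t\pa_x^3}$, and $\Pi_K$ for the projection on the frequencies $|n|\le K$.

In exponents, $c$ and $C$ are positive absolute constants which may change from line to line. Fix $\delta>0$ small with respect to them, and then $\theta>0$ much smaller than $\delta$. Given a large $N_0$, define
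\[
w_k=N_k^{-1/4+\delta/2},\quad w_{k+1}=N_k^{-1-\theta},\quad T_{k+1}=N_k^{-3},\quad \ve_k=N_k^{-\delta},\quad \nu_k=\ve_k^{1/20}.
\]
The first two relations determine $N_{k+1}\in[N_k^{4+8\delta},N_k^5]$. Put $\rho_k=|x|+t^{1/3}+w_k$. We also need integers $s_k$ with $s_0=\lceil\theta^{-2}\rceil$ and $s_k\le s_{k+1}\le s_k+1$, and we set $m_k=2\lceil s_k/\theta^2\rceil$.

In statements about the index $k$, the constants implied by $\lesssim$, $\approx$, $O$ depend only on $s_k$ and on $\kappa,u_*,\delta,\theta$. The statements hold once $N_k$ exceeds a threshold depending on the same quantities. We take $N_0$ large and let $s_k\to\infty$ so slowly that these thresholds are always met.

When $k$ is fixed we omit it, and the subscripts $+$ and $-$ stand for $k+1$ and $k-1$. We write $A\preceq B$, or $A=O_\theta(B)$, if $|A|\lesssim N^{C\theta}B$. This absorbs all powers of $\log N$. Note that
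\begin{equation}\label{scales}
Nw^4\ve^2=1,\qquad w^3\le T\preceq w^3 .
\end{equation}

\section{Existence of Positive Solutions with Deep Wells}

\subsection{A profile for the Airy equation}
We need a well which vanishes to high order and which the linear flow fills without creating negative values.

\begin{lemma}\label{profile}
Let $m\ge4$ be even. There is a function $V$ on $\R$, smooth away from $0$ and equal to $1$ outside a compact set, such that for all $\tau\ge0$ and $0\le j\le m$,
\[
S(\tau)V\gtrsim\varrho^m,\qquad |\pa_y^jS(\tau)V|\lesssim\varrho^{m-j},\qquad \varrho=\min(1,|y|+\tau^{1/3}).
\]
\end{lemma}
\begin{proof}
Let $\Phi(y)=\int_y^\infty\mathrm{Ai}$, so that $S(\tau)\mathbf 1_{y<0}=\Phi(y/(3\tau)^{1/3})$. The function $\Phi$ is bounded and $\Phi(-\infty)=1$. It is also known to be positive. Indeed, if $\Phi(y_0)=0$, multiplying $\Phi'''=y\Phi'$ by $\Phi$ would give $\Phi'(y_0)^2=-\int_{y_0}^\infty\Phi^2$.

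\smallskip\noindent{\bf Step 1: upper bounds.}
Let $V$ be any function which is smooth away from $0$, constant near $\pm\infty$, and a multiple of $y^m$ on each side near $0$. For $j\le m$, $V^{(j)}$ has bounded variation, so $S(\tau)V^{(j)}$ is bounded. For $j=m-1,m-2$ its Fourier transform is $O(|\xi|^{j-m-1})$, so $S(\tau)V^{(j)}-V^{(j)}=O(\tau^{(m-j)/3})$. For smaller $j$ we integrate $\pa_\tau S(\tau)V^{(j)}=-S(\tau)V^{(j+3)}$. This gives the upper bounds, and also
\begin{equation}\label{taylor}
|S(\tau)V-V|\lesssim\tau\varrho^{m-3}.
\end{equation}

\noindent{\bf Step 2: the lower bound.}
Let $V_L$ be as in Step 1 and nonincreasing. We take it equal to $1$ for $y\le-1$, to $y^m$ for small $y<0$, and to $0$ for $y\ge0$. Then
\[
S(\tau)V_L(y)=\int|V_L'(z)|\,\Phi\big((y-z)/(3\tau)^{1/3}\big)\,dz\ge0.
\]
Keeping only $z\ge\min(y,0)-\tau^{1/3}$, we get $S(\tau)V_L\gtrsim_R\varrho^m$ for $y\le R\tau^{1/3}$.

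Let $V_R(y)=V_L(-y)$. If $R$ is large, then $S(\tau)V_R\gtrsim\varrho^m$ for $y\ge R\tau^{1/3}$. This follows from \eqref{taylor} when $\tau^{1/3}\le R^{-1/2}$, and from $\Phi(+\infty)=0$ otherwise. Hence $V=V_L+\lambda V_R$ satisfies the lower bound for small $\lambda>0$. Its limits at $-\infty$ and $+\infty$ are $1$ and $\lambda$.

\smallskip\noindent{\bf Step 3: equal limits.}
Suppose that $V$ satisfies the lower bound and has limits $1$ and $\lambda<1$. Then $S(\tau)V=\lambda+(1-\lambda)\Phi(y/(3\tau)^{1/3})+O(\tau^{-1/3})$, which exceeds $\lambda/2$ for $\tau\ge\tau_0$. Add to $V$ the function $\eta\lambda V_R(y/\Lambda)$, where $0<\eta\le(4\sup|1-\Phi|)^{-1}$. Its evolution is bounded by $\lambda/4$. For $\tau\le\tau_0$ it is at least $-O(\Lambda^{-3})\varrho^m$, by \eqref{taylor}. So for large $\Lambda$ the lower bound persists, and $\lambda$ is replaced by $(1+\eta)\lambda$. Finitely many such steps lead to $\lambda=1$.
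\end{proof}

Take $m=m_k$ and convolve $V$ with a standard nonnegative mollifier of width $N^{-\theta}$. Let $V_k(x)$, $x\in\T$, be the value of the result at $y=Nx$. For $0\le t\lesssim N^{-3}$ we then have
\begin{equation}\label{Vk}
S(t)V_k\approx\min(1,N\rho_+)^m,\qquad
|\pa_x^jS(t)V_k|\lesssim\begin{cases}N^m\min(\rho_+,N^{-1})^{m-j},&j\le m,\\ N^mw_+^{m-j},&j\ge m.\end{cases}
\end{equation}
Moreover, $S(t)V_k-1$ and its derivatives are smaller than any power of $N$ for $|x|\ge N^{-1/2}$. Indeed, for bounded $\tau$, each factor $y$ commuted through $S(\tau)$ costs two derivatives, hence at most $N^{2\theta}$. This gives the decay, and shows that periodization is harmless.

\subsection{Nested wells}
Our initial data are defined by
\begin{equation}\label{data}
\vp_0=u_*+w_0^4,\qquad h_k=\vp_k(0),\qquad \vp_{k+1}=(\vp_k+h_kr_k)V_k.
\end{equation}
Here $r_0=0$. For $k\ge1$, $r_k$ is a real trigonometric polynomial of degree at most $3N_k$, whose coefficients have absolute sum at most $\ve_k^{1/2}$. It will be chosen later. For any such choice,
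\begin{equation}\label{databd}
h\lesssim\vp\lesssim1,\qquad |\pa_x^j\vp|\lesssim_j w^{-j}\vp,\qquad h_+\approx hN^{-\theta m},\qquad h\ge N^{-\theta m}.
\end{equation}
We argue by induction. Since $\vp=h(1+o(1))$ for $|x|\le N^{-1/2}$, all but the derivative bound follow from \eqref{Vk}. For the latter, write
\[
\vp_k=\vp_0\prod_{l<k}V_l+\sum_{i<k}h_ir_i\prod_{i\le l<k}V_l ,
\]
and let $\vp_k^*$ be the same expression with $r_i$ replaced by $\ve_i^{1/2}$. We have $|\pa_x^jV_l|\lesssim w_{l+1}^{-j}V_l$ and $\sum_{l\le k}w_l^{-1}\le2w_k^{-1}$. Leibniz' rule thus gives $|\pa_x^j\vp_k|\lesssim w_k^{-j}\vp_k^*$, uniformly in the number of factors. Finally $\vp_k^*/\vp_k\le\prod_i(1+\ve_i^{1/4})\le2$.

Let $b_k$ be the solution of \eqref{eq} with datum $\vp_k$.

\begin{lemma}\label{well}
For $k\ge0$, the solution $b_+$ is smooth and positive on $[0,T_+]$, and there
\[
b_+\approx\vp\min(1,N\rho_+)^m,\qquad |\pa_x^jb_+|\lesssim w_+^{-j}b_+\quad(j\le2m),\qquad |\pa_x^mb_+|\lesssim hN^m.
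\]
\end{lemma}
\begin{proof}
Let $B=\vp\min(1,N\rho_+)^m$ and $\ell=N^{-1}(B/h)^{1/m}$. Then $\ell$ is nondecreasing in $t$, and $w_++t^{1/3}\lesssim\ell\lesssim N^{-1+\theta}$ by \eqref{databd}. Put $B_j=hN^m\ell^{m-j}$ for $j\le m$ and $B_j=hN^mw_+^{m-j}$ for $j\ge m$. Then
\[
B_0=B,\qquad B_{j+1}\lesssim B_j/w_+,\qquad B_iB_j\lesssim B\,B_{i+j}.
\]
Write $b_+=\beta Y+e$, with $\beta=\vp+hS(t)r$ and $Y=S(t)V_k$. Thus $e(0)=0$ and
\[
e_t+e_{xxx}=-f(b_+)_x-R,\qquad R=\vp'''Y+3\beta_{xx}Y_x+3\beta_xY_{xx}.
\]
For $|x|\le N^{-1/2}$ we have $\beta\approx h$ and $|\pa_x^j\beta|\lesssim h\ve^{1/2}N^j$, $j\ge1$. Elsewhere $Y-1$ is negligible and $N^{-1}\lesssim\ell\le w$. So \eqref{Vk} and \eqref{databd} give
\[
\beta Y\approx B,\qquad|\pa_x^j(\beta Y)|\lesssim B_j,\qquad|\pa_x^jR|\preceq\ve^{1/2}N^3B_j.
\]
For $i\ge1$ we have $\|\pa_x^iY\|_2=\|\pa_x^iV_k\|_2\lesssim N^{-1/2}\|\pa_x^iV_k\|_\infty$. Hence $\|\pa_x^jR\|_2\preceq\ve^{1/2}N^{5/2}B_j$ for $j\ge m$.

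Assume, as a bootstrap hypothesis, that $|\pa_x^je|\le\ve^{1/4}B_j$ for $j\le2m$ and that $\|\pa_x^{2m+1}e\|_2\le B_{2m+1}$. Then $b_+\approx B$, and the chain rule gives $|\pa_x^jf(b_+)|\lesssim B_j\log N$ for $j\le2m$. For $m\le j\le2m+1$ it also shows that $\pa_x^{j+1}f(b_+)-f'(b_+)\pa_x^{j+1}e$ is $O(B_{j+1}\log N)$ in $L^2$. Since $|\pa_xf'(b_+)|\lesssim1/w_+$ and $t\le N^{-3}$, the energy estimate yields
\[
\|\pa_x^je\|_2\preceq\ve^{1/2}N^{-1/2}B_j,\qquad m\le j\le2m+1.
\]
By interpolation, $|\pa_x^je|\preceq\ve^{1/2}B_j$ for $m\le j\le2m$. The same bound follows for $j<m$ by downward induction from
\[
|\pa_x^je|\le\int_0^t\big(|\pa_x^{j+3}e|+|\pa_x^{j+1}f(b_+)|+|\pa_x^jR|\big)\,dt'.
\]
The losses do not accumulate, because $tB_{j+3}\lesssim B_j$ for $j\le m-3$, while $tB_{j+3}\preceq B_j$ for $j=m-1,m-2$. This improves the hypothesis and proves the lemma.
\end{proof}

\section{A Wave Packet in a Well}

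Throughout this section $k\ge1$ and $r_0,\dots,r_{k-1}$ are fixed, and $0\le t\le T$. Set
\[
q=h/b,\qquad a=f'(b),\qquad G(x)=\frac{w^2}{w^2+\sin^2(x/2)},\qquad t_0=N^{-2}.
\]
By Lemma \ref{well},
\begin{equation}\label{q}
q\approx(w/\rho)^{m_-}\ \text{ if }|x|\le1/N_-,\qquad q\lesssim N^{-100}\ \text{ otherwise}.
\end{equation}
Hence $q\lesssim G$, and we note that $\av G\approx w$ and $|a|\lesssim\log N$. The same lemma and \eqref{eq} bound $\pa_t^i\pa_x^ja$ and $q^{-1}\pa_t^i\pa_x^jq$ by $O(w^{-3i-j})$ when $i\le1$, $j\le m_-$ and $i+j>0$.

If $u$ is a positive solution, then $U=(u-b)/h$ satisfies
\begin{equation}\label{U}
U_t+U_{xxx}+(aU+g(U))_x=0,\qquad g(U)=\frac\kappa q\Psi(qU)=\sum_{j\ge2}c_jq^{j-1}U^j,
\end{equation}
where $c_j=\kappa(-1)^j/(j(j-1))$ and the series is used only for small $U$. Primes on $g$ are derivatives in $U$. Proposition \ref{ws} gives
\begin{equation}\label{mass}
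\Big|\frac d{dt}\av{U^2}\Big|\lesssim w^{-1}\av{U^2},\qquad\text{and we have}\quad T/w\le N^{-0.4}.
\end{equation}

Let $X(t)=\int_0^t\av a$ and $e_n=e^{in(x-X(t))+in^3t}$. We expand functions as $F=\sum F_n(t)e_n$, and write
\[
\dot F=\sum F_n'(t)e_n=(\pa_t+\pa_x^3+\av a\pa_x)F,\qquad \|F\|=\sum(1+|n|/N)^3|F_n|.
\]
This is an algebra norm.

\subsection{Choice of the packet}
Call a tuple of integers \emph{resonant} if
\[
\min|n_i|\ge N^{1/2},\qquad \Big|\sum n_i\Big|\le N^{0.3},\qquad\Big|\sum n_i^3\Big|\le N^{0.9}.
\]
We will use four frequencies of the form
\[
(p_1,p_2,p_3,p_4)=(P+1,\,Q-2,\,P-1,\,Q+2).
\]
Their detuning is $\Delta=p_1^3+p_2^3-p_3^3-p_4^3=6(P^2-2Q^2)-14$. The numbers $\pm p_j$ are called \emph{special}, and $\pm p_1,\pm p_2$ are called \emph{pumps}.

\begin{lemma}\label{res}
Resonant pairs have the form $(n,-n)$, and there are no resonant triples. One can choose $Q\in[N,2N]$ and $P>0$ so that $\Delta\approx\nu w^{-3}$ and every resonant quadruple with $n_1,n_2$ special has the following properties.
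\begin{itemize}
\item[(a)] If $n_1+n_2=0$, then $n_3+n_4=0$. Otherwise $|n_3|+|n_4|\lesssim N$.
\item[(b)] If $n_1,n_2$ are pumps, or if $n_3$ is also special, then the quadruple consists of two opposite pairs or is a permutation of $\pm(p_1,p_2,-p_3,-p_4)$.
\end{itemize}
\end{lemma}
\begin{proof}
The claim on pairs follows from $|n^3+n'^3|\approx|n+n'|\max(|n|,|n'|)^2$, and so does (a) for the $P,Q$ chosen below. For a triple with sum $\mu$ we have $\sum n_i^3=3n_1n_2n_3+O(|\mu|\max n_i^2)$. The first term has modulus $\gtrsim N^{1/2}\max n_i^2$, so the triple is not resonant.

Let $\eta=\nu w^{-3}/N\in[N^{-0.26},N^{-1/4}]$. As $\sqrt2$ is badly approximable, any $O(1/\eta)$ consecutive integers include a $Q$ such that $P-\sqrt2Q\in[\eta,2\eta]$ for some integer $P$. This gives $\gtrsim N^{0.74}$ pairs. Only $O(N^{0.65})$ integers below $3N$ have squarefree part at most $2N^{0.3}$. We choose a pair for which no $p_j$ is among them.

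In (b), if two special entries cancel we use (a). Otherwise, after a permutation and a change of sign, one of two cases occurs.

\smallskip\noindent{\bf Case 1: $n_1=n_2=p_j$.} With $\mu=\sum n_i$ we have
\[
4\sum n_i^3=\mu^3+3(2p_j-\mu)\big(2p_j\mu-(n_3-n_4)^2\big).
\]
Hence $2p_j\mu=(n_3-n_4)^2$. By our choice $\mu=0$, so $n_3=n_4=-p_j$.

\smallskip\noindent{\bf Case 2: $n_1=P+i_0$ and $n_2=\sigma(Q+j_0)$}, with $i_0,\sigma=\pm1$ and $j_0=\pm2$. The identity $4(n^3+n'^3)=(n+n')^3+3(n+n')(n-n')^2$ shows that $|n_3-n_4|=|n_1-n_2|+O(N^{0.3})$. We may thus write $n_3=-(P+i_0+l)$ and $n_4=-\sigma(Q+j_0+l')$, with $l,l'=O(N^{0.3})$. Then $\sum n_i^3=-3Q^2(2l+\sigma l')+O(N^{1.6})$, so $l'=-2\sigma l$. If $l=0$ we have two opposite pairs. Otherwise, dividing $\sum n_i^3$ by $3Ql$ gives
\[
\sqrt2\,(l+2i_0)+4(\sigma l-j_0)=O(N^{-0.1}).
\]
So $l$ is bounded, and by irrationality $l=-2i_0=\sigma j_0$. This is the quadruple in the statement.
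\end{proof}

The amplitudes $v_1,\dots,v_4$ of the special modes will approximately solve
\begin{equation}\label{ode}
v_j'=ip_j\gamma(t)\frac{\pa H}{\pa\bar v_j},\qquad H(v,t)=I^2-\frac12\sum|v_j|^4+4\re\big(v_1v_2\bar v_3\bar v_4e^{i\Delta t}\big),
\end{equation}
where $I=\sum|v_j|^2$ and $\gamma=\kappa\av{q^2}/2$. Let $\tau(t)=\sqrt3E\int_0^t\gamma$, where the constant $E>0$ is determined by
\begin{equation}\label{gain}
e^{\tau(T)}\,N^{1-\theta m}\,\ve^{-1}\,\ve_+^4w_+^4\nu_+^6=1.
\end{equation}
Put $A_j=(E/p_j)^{1/2}$ for $j=1,2$. Since $\tau(T)\approx\log N$ and $\int_0^T\gamma\approx w^4$, we have $E\approx w^{-4}\log N$ and $A_j\approx\ve\sqrt{\log N}$.

System \eqref{ode} has the solution $(A_1e^{i\vartheta_1},A_2e^{i\vartheta_2},0,0)$, where $\vartheta_j(0)=0$ and $\vartheta_j'=p_j\gamma(2A_1^2+2A_2^2-A_j^2)$. Around it we use the coordinates
\begin{equation}\label{coord}
\begin{gathered}
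v_j=A_je^{i\vartheta_j}(1+\zeta_j)\quad(j=1,2),\qquad v_3=A_2e^{i\vartheta_1}\zeta_3,\qquad v_4=A_1e^{i\vartheta_2}\zeta_4,\\
\zeta_{\rm u}=\zeta_3+e^{i\pi/3}\bar\zeta_4,\qquad \zeta_{\rm s}=\zeta_3+e^{-i\pi/3}\bar\zeta_4 .
\end{gathered}
\end{equation}
We have $e^{i\Delta t}=1+O_\theta(\nu)$ and $p_{j+2}/p_j=1+O(1/N)$. Up to these errors, the linearized system contains $\zeta_3'=iE\gamma(\zeta_3+2\bar\zeta_4)$ and $\zeta_4'=iE\gamma(\zeta_4+2\bar\zeta_3)$. In full it reads
\begin{equation}\label{lin}
\zeta_{\rm u}'=\tau'\zeta_{\rm u},\qquad\zeta_{\rm s}'=-\tau'\zeta_{\rm s},\qquad\zeta_j'=i\tau'\ell_j(\re\zeta_1,\re\zeta_2)\quad(j=1,2),
\end{equation}
with bounded real linear forms $\ell_j$. In particular $\zeta_1,\zeta_2$ grow at most linearly in $\tau$.

A \emph{seed} is a complex number $\sigma$ with $|\sigma|\le2\nu^2$. Let $v^\sigma\in\mathbb C^4$ be the point whose coordinates at $t=0$ are $\zeta_{\rm u}=\sigma$ and $\zeta_{\rm s}=\zeta_1=\zeta_2=0$. In \eqref{data} we take
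\begin{equation}\label{packet}
r=2\re\sum_{j=1}^4v_j^\sigma e^{ip_jx}+\Pi_{N^{1/4}}\int_0^TS(-t)\pa_xF^\sigma\,dt,\qquad F^\sigma=\kappa qI(v^\sigma)+\kappa q^3H(v^\sigma,0).
\end{equation}
The second term will cancel the part of the impulse that does not depend on the signal. Its norm is $O(N^{1/2}wT)=O(N^{-0.4})$, so $r$ is admissible. We denote the resulting datum and solution by $\vp_+^\sigma$ and $b_+^\sigma$.

\begin{definition}
A smooth solution $u$, defined from time $T_+$ on, \emph{enters stage $k$ with seed $\sigma$} if $\|u(T_+)-b_+^\sigma(T_+)\|_{H^s}\le hN^{-10}$. Its \emph{signal} is
\[
Z(t)=\big(\bar U_{p_1}U_{p_3}+e^{i\pi/3}U_{p_2}\bar U_{p_4}\big)/(A_1A_2).
\]
\end{definition}

\subsection{The initial layer and the high frequencies}
We have $(\vp_+^\sigma-\vp)/h=r+D^0$, where $D^0=(\vp/h+r)(V_k-1)$ represents the next well. It is supported in $|x|\lesssim1/N$, and $|\pa_x^jD^0|\lesssim N^j$ for $j\le m$. So its Fourier coefficients are $N^{-1}d(n/N)$, with $|d(\xi)|+|d'(\xi)|\lesssim(1+|\xi|)^{-m}$.

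By van der Corput's third derivative test \cite[Theorem 5.11]{Tit}, a sum of $e^{i(nx+n^3t)}$ over $K$ consecutive integers is $O(Kt^{1/6}+K^{1/2}t^{-1/6})$. Partial summation gives
\begin{equation}\label{vdc}
\|\pa_x^jS(t)D^0\|_\infty\lesssim N^j\big(t^{1/6}+(N^3t)^{-1/6}\big),\qquad j\le3.
\end{equation}
On $[t_0,T]$ the right side is $O(N^{j-1/9})$.

Next, \eqref{mass} gives $\|b_+^\sigma-b\|_2\lesssim h$, and Lemma \ref{well} gives $|\pa_x^m(b_+^\sigma-b)|\lesssim hN^m$. By interpolation,
\begin{equation}\label{bb}
\|b_+^\sigma-b\|_{H^s}\lesssim hN^s\qquad\text{on }[0,T_+].
\end{equation}

\begin{lemma}\label{layer}
If $u$ enters stage $k$, then it exists on $[T_+,t_0]$, and there
\[
u\approx b,\qquad\|U\|_{H^s}\lesssim N^s,\qquad\|U-S(t)(r+D^0)\|\lesssim N^{-1/3}.
\]
\end{lemma}
\begin{proof}
The $H^s$ bound holds at $T_+$ by \eqref{bb}. As long as $u\gtrsim h$, $|U|\lesssim1$ and $|U_x|\lesssim N$, the usual energy estimate gives $\frac d{dt}\|U\|_{H^s}\lesssim N(\|U\|_{H^s}+N^s)$, so the bound persists. It makes the frequencies above $N^{1+\delta}$ negligible.

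For the other frequencies we use Duhamel's formula, for $b_+^\sigma$ on $[0,T_+]$ and for $u$ afterwards. The flux $aU+g(U)$ is $O(\log N)$ in $L^2$, so its contribution has norm $O(t_0N^{3/2+C\delta})$. This proves the last bound, which implies $|U|\lesssim1$ and $|U_x|\lesssim N$.

It remains to recover $u\gtrsim h$, which then gives $u\approx b$. We have $u/h=b/h+S(t)D^0+o(1)$. If $N^3t$ exceeds a large constant, we use \eqref{vdc}. Otherwise we use $\|D^0-(V_k-1)\|\lesssim\ve^{1/2}$. For $|x|\ge N^{-1/2}$ this gives $S(t)D^0=o(1)$. For $|x|\le N^{-1/2}$ we have $b/h=1+o(1)$, so $u/h=S(t)V_k+o(1)\gtrsim1$ by \eqref{Vk}.
\end{proof}

Put $\bar\ve=N^\theta\ve$ and
\[
M_1=N^{1+0.6\delta},\qquad M_2=N^{1+0.62\delta},\qquad M=N^{1+0.65\delta}.
\]
The next lemma will let us discard the frequencies above $M$, both in \eqref{U} and in the linearized equation
\begin{equation}\label{W}
W_t+W_{xxx}+\big((a+g'(U))W\big)_x=0.
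\end{equation}

\begin{lemma}\label{energy}
Suppose that $|\pa_x^jU|\lesssim\bar\ve N^j$ for $j\le3$ on $[t_0,t_1]$, and that $\|U(t_0)\|_{H^s}\lesssim N^s$. Then $\|U\|_{H^s}\lesssim M_1^s$ on $[t_0,t_1]$. Suppose further that $W$ solves \eqref{W} on $[t,t_1]\subset[t_0,t_1]$, obeys the same pointwise bounds, and satisfies $\|W(t_1)\|_{H^{s-2}}\lesssim N^{s-2}$. Then $\|W\|_{H^{s-2}}\lesssim M_2^{s-2}$ on $[t,t_1]$.
\end{lemma}
\begin{proof}
Let $\alpha=g'(U)$, and let $(Y,F,l,M_*)$ be either $(U,g(U),s,M_1)$ or $(W,\alpha W,s-2,M_2)$. In this proof $Y_j=\pa_x^jY$. Put $K=\bar\ve N^3M_*^{l-3}\in[N^l,M_*^l]$ and $\mathcal Q=\int G(Y_l^2+K^2)\,dx$. Define $R$ by
\[
\pa_x^{l+1}F=\alpha Y_{l+1}+(l+1)\alpha_xY_l+\tbinom{l+1}2\alpha_{xx}Y_{l-1}+R.
\]

\noindent{\bf Step 1.} We claim that
\begin{equation}\label{loc}
\int GY_{l-1}^2\lesssim M_*^{-2}\mathcal Q,\qquad\int|RY_l|\lesssim\bar\ve N^3M_*^{-2}\mathcal Q.
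\end{equation}
Divide $\T$ into intervals $J$ of length $\approx w$. On each of them $G$ is comparable to a constant, and we use normalized measure. Define $M_J\ge M_*$ by $\|Y_l\|_{L^2(J)}+K=\bar\ve N^3M_J^{l-3}$. The Gagliardo--Nirenberg inequality for $Y_3$ gives
\[
\|Y_j\|_{L^p(J)}\lesssim\bar\ve N^3M_J^{j-3},\qquad p=2(l-3)/(j-3),\quad3\le j\le l.
\]
This implies the first claim. The second follows once we show that $\|R/G\|_{L^2(J)}\lesssim\bar\ve^2N^6M_J^{l-5}$.

For $Y=U$, the terms of $R$ are bounded by $Gw^{-j_0}\prod_i|Y_{j_i}|$. There are at least two factors, $0\le j_i\le l-2$, and $j_0+\sum j_i=l+1$. Hence $\sum\max(j_i-3,0)\le l-5$, and H\"older's inequality gives the bound.

For $Y=W$ we may use the first assertion of the lemma. By interpolation it gives $|\pa_x^i\alpha|\lesssim G\bar\ve N^3(N^\theta M_1)^{i-3}$ for $3\le i\le s-1$. Now $R$ is a combination of the terms $\pa_x^i\alpha\,Y_{l+1-i}$, $i\ge3$. The bound is immediate if $l+1-i\ge3$. In the three other terms it follows from the smallness of $(N^\theta M_1/M_2)^{l-5}$.

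\smallskip\noindent{\bf Step 2.} We have $|\alpha_t|+|\alpha_{xxx}|\lesssim\bar\ve N^3G$. Integration by parts and \eqref{loc} give
\[
\frac d{dt}\int Y_l^2=-(2l+1)\int\alpha_xY_l^2+O\big(\bar\ve N^3M_*^{-2}\mathcal Q+w^{-1}(\|Y_l\|_2^2+K^2)\big).
\]
For any smooth $\beta$ we also have
\[
\frac d{dt}\int\beta Y_{l-1}^2=-3\int\beta_xY_l^2+\int(\beta_t+\beta_{xxx})Y_{l-1}^2-2\int\beta Y_{l-1}\pa_x^l(aY+F).
\]
The last term is $O_\theta(\|\beta\|_\infty M_*^{-1}(\|Y_l\|_2^2+K^2))$. Take $\beta=-\frac{2l+1}3\alpha\pm\Lambda\beta_0$, where $\Lambda=N^\theta\bar\ve N^3M_*^{-2}$ and $\beta_0=O(w)$ is a primitive of $G-\av G$. The sign is $+$ for $U$ and $-$ for $W$. Then $\mathcal E=\int(Y_l^2+\beta Y_{l-1}^2)+K^2$ is comparable to $\|Y_l\|_2^2+K^2$, and
\[
\pm\mathcal E'\le-3\Lambda\int GY_l^2+o(\Lambda)\mathcal Q+O(\Lambda w+w^{-1})\mathcal E\le O(\Lambda w+w^{-1})\mathcal E.
\]
By \eqref{scales}, $\Lambda wT\preceq\ve^{-1}(N/M_*)^2\le N^{-0.2\delta}$. Gronwall's lemma ends the proof.
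\end{proof}

Under these hypotheses, the parts of $U,\dot U,W,\dot W$ at frequencies above $M$ have norm $O(N^{-200})$, because $s\ge\theta^{-2}$.

\subsection{Averaging}
We work on a subinterval of $[t_0,T]$. Write $F\simeq\tilde F$ if, on every smaller interval, the sequence $\int(F_n-\tilde F_n)\,dt$ has norm $O(N^{-c})$. We use three classes of functions.
\begin{itemize}
\item $F$ is \emph{regular} if $\|F\|\lesssim1$ and $\|\dot F\|\lesssim N^{1.15}$.
\item $F$ is \emph{slow} if $\|F\|\lesssim1$, $\|\dot F\|\lesssim N^{0.8}$, and $F_n=0$ for $|n|<N^{1/2}$.
\item $\chi$ is \emph{localized} if $|\pa_t^i\pa_x^j\chi|\lesssim N^{(3i+j)/4}G$ for $i\le1$ and $j\le1000$.
\end{itemize}
A localized function is expanded as $\chi=\sum\chi_\mu(t)e^{i\mu(x-X)}$. Then $|\chi_\mu|+N^{-3/4}|\chi_\mu'|\lesssim w$, and the terms with $|\mu|>N^{0.3}$ are negligible. We have
\[
\pa_x(\chi F^1\cdots F^j)=\sum in\,\chi_\mu F^1_{n_1}\cdots F^j_{n_j}e^{i\Omega t}e_n,\qquad \mu=n-\sum n_i,\quad\Omega=\sum n_i^3-n^3.
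\]
Let $\cB_1(\chi;F^1,\dots,F^j)$ be the part of this sum with $|n|\le M$, $|\mu|\le N^{0.3}$ and $|\Omega|\le N^{1.2}$. Define $\cB_2$ in the same way with $|\Omega|\le N^{0.9}$. Finally, let
\begin{equation}\label{D}
D(x,t)=(S(t)D^0)(x-X(t)-\xi(t)),\qquad \xi(t_0)=0,\quad|\xi'|\lesssim w.
\end{equation}
Then $D$ is regular, and it is slow up to an error of norm $O(N^{-1/2})$.

\begin{lemma}\label{aver}
Let $\chi$ be localized.
\begin{itemize}
\item[(i)] The terms of $\cB_1$ with $|n|\le K$, where $K\ge N^{0.8}$, have total norm $O(wK\prod\|F^i\|)$.
\item[(ii)] If the $F^i$ are regular, then $\Pi_M\pa_x(\chi F^1\cdots F^j)\simeq\cB_1$ and $\Pi_M\pa_x((a-\av a)F^1)\simeq0$.
\item[(iii)] If the $F^i$ are slow, then $\cB_1\simeq\cB_2$. Moreover, the non-resonant tuples $(n_1,\dots,n_j)$ contribute $O(N^{-1-c})$ to $\int\av{\chi F^1\cdots F^j}\,dt$.
\item[(iv)] If $F^1=D$ and $\|F^i\|\lesssim1$, then the part of $\cB_1$ with $n\ne n_1$ is $\simeq0$.
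\item[(v)] If $|F|\lesssim GD^2$, then $\|\Pi_MF\|\lesssim1$ and $\Pi_M\pa_xF\simeq0$.
\end{itemize}
Statements {\rm(ii)} and {\rm(iii)} remain true when the frequencies are restricted to a set independent of time.
\end{lemma}
\begin{proof}
Recall that $wMT\lesssim N^{C\delta}$.

(i) Fix $n_1,\dots,n_j$. The sum of $|n|$ over those $|n|\le K$ for which $n^3$ lies in a given interval of length $R\le2N^{1.2}$ is $O(K+R^{2/3})=O(K)$.

(ii) By the same count, $\sum_{|\Omega|>R}|n|/|\Omega|\lesssim M\log N/R$. Integrate $e^{i\Omega t}$ by parts in the terms with $|\Omega|>N^{1.2}$. The error is $\preceq wMN^{-1.2}(1+TN^{1.15})\lesssim N^{-0.05+C\delta}$.

For the term with $a$, expand $a$ like $\chi$. Then $\|a\|\lesssim w^{-1/2}\log N\le N^{1/8}$. So the frequencies $|n|,|n_1|\le N^{0.6}$ contribute $O(TN^{0.6+1/8})=O(N^{-0.02})$. For the others $\mu\ne0$ and $|n|/|\Omega|\lesssim N^{-0.6}/|\mu|$. By Cauchy--Schwarz, $\sum_{\mu\neq0}(|a_\mu|+N^{-3/4}|a_\mu'|)/|\mu|\preceq1$. An integration by parts thus leaves an error $\preceq N^{-0.6}TN^{1.15}\le N^{-0.1}$.

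(iii) We integrate by parts in the terms with $|\Omega|>N^{0.9}$. All time derivatives now cost $N^{0.8}$, so the two errors are $\preceq wMTN^{-0.1}$ and $\preceq wTN^{-0.1}$.

(iv) Fix $n_2,\dots,n_j$ and $\mu$, and hence $n-n_1\ne0$. Then $\Omega$ is a quadratic polynomial in $n_1$ with nonzero integer leading coefficient. So $O(N^{0.6})$ values of $n_1$ occur. There are $O(N^{0.3})$ values of $\mu$, and the weighted coefficients of $D$ are $O(1/N)$. The norm is therefore $O(wMN^{-0.1})$.

(v) We have $\|\Pi_MF\|\lesssim N^{1/2+C\delta}\|D\|_2\|D\|_\infty\lesssim1$. Since $\sum_{n\ne n'}|n^3-n'^3|^{-1}<\infty$, any constants $\phi_n$ satisfy
\[
\iint G\,\Big|\sum\phi_ne^{i(nx+n^3t)}\Big|^2dx\,dt\lesssim w\Big(T\sum|\phi_n|^2+\sup|\phi_n|^2\Big).
\]
Translations by $X$ and $\xi$ do not affect this, as they are $o(w)$. In particular $\iint GD^2\lesssim wT/N$. By duality we must bound $\iint F\phi$, where $\phi=\sum_{|n|\le M}\phi_ne_n$ and $|\phi_n|\lesssim N^{1+C\delta}$. By Cauchy--Schwarz and \eqref{vdc}, this integral is
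\[
\lesssim\|D\|_\infty(wT/N)^{1/2}(wTN^{3+C\delta})^{1/2}\lesssim N^{-1/9+C\delta}.\qedhere
\]
\end{proof}

For $\chi=q^{j-1}$ the constants in this lemma grow at most exponentially in $j$. It can therefore be applied termwise to the power series of $g$, $g'$ and $g''$ at a function of norm $O(\bar\ve)$.

\subsection{The four-wave approximation}
From now on we take $\xi'=\av{g'(U)}$ in \eqref{D}. Put $z=U-D$ and $v_j=z_{p_j}$. Let $v$ be the part of $z$ at the special frequencies, and define $\zeta$ by \eqref{coord}.

\begin{proposition}\label{nonlin}
Let $u$ enter stage $k$ with seed $\sigma$, and let $t_1\in[t_0,T]$. Suppose that $|Z|\le\nu$ on $[t_0,t_1]$ as long as $u$ exists. Then $u$ exists up to $t_1$, with $u\approx b$ and $\|U\|_{H^s}\lesssim M_1^s$. On $[t_0,t_1]$, $z$ is slow up to an error of norm $O(N^{-c})$, and $\|z-v\|\le\ve^{1.9}$. With $y=\max_{[t_0,t_1]}|Z|$ we have
\begin{gather}
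|\zeta_1|+|\zeta_2|+|\zeta_{\rm s}|+|Z-\zeta_{\rm u}|+\big|\zeta_{\rm u}(t)-e^{\tau(t)-\tau(t_1)}Z(t_1)\big|\preceq\nu y+\ve,\label{zeta}\\
H(v(t),t)-H(v^\sigma,0)=-4\Delta\int_{t_0}^t\im\big(v_1v_2\bar v_3\bar v_4e^{i\Delta t'}\big)\,dt'+O_\theta(\ve^5).\label{dH}
\end{gather}
\end{proposition}
\begin{proof}
Our bootstrap hypothesis is $\|z-v\|\le\ve^{1.9}$ and $\zeta_*:=\sup|\zeta|\le N^\theta\nu$. It holds at $t_0$, since by Lemma \ref{layer} the coefficients of $z(t_0)$ differ from those of $r$ by $O(N^{-1/3})$ in norm. Together with \eqref{vdc}, it gives $u\approx b$, $|\xi'|\lesssim w$, and the assumptions of Lemma \ref{energy}. So the solution continues as long as the hypothesis holds.

\smallskip\noindent{\bf Step 1: reduction to resonant terms.} From \eqref{U},
\[
\dot z=-\pa_x\Big[(a-\av a)U+g(z)+\big(g'(z)-\av{g'(z)}\big)D+O(GD^2)\Big]+O(w\|D\|_\infty)D_x ,
\]
where the last coefficient depends only on $t$. Hence $\|\dot z\|\lesssim MN^{1/8}$, and $z$ is regular. The term with $g'(z)$ has no part with $n=n_1$, where $n_1$ is the frequency of $D$. So parts (ii), (iv) and (v) of Lemma \ref{aver} give
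\[
\dot z\simeq-\sum_jc_j\cB_1(q^{j-1};z,\dots,z).
\]
By part (i), the right side has norm $O(wM)\le N^{0.8}$, and its part with $|n|\le N^{0.8}$ is $\simeq0$. Integrating its part with $|n|\ge N^{1/2}$, we obtain a slow function within $O(N^{-c})$ of $z$. By (i) and (iii) we may now keep only the terms for which $(n_1,\dots,n_j,-n)$ is resonant.

\smallskip\noindent{\bf Step 2: the resonant terms.} There are none with $j=2$. In the others we write $z=v+(z-v)$ and estimate the norm in $L^1_t$ by Lemma \ref{aver}(i). We use $wNT\preceq\ve^{-2}$ and $wMT\preceq\ve^{-2.65}$.

The terms with $j\ge4$ and only factors $v$ have $|n|\lesssim jN$, and give $O_\theta(\ve^2)$. The other terms with $j\ge4$ give $O_\theta(\ve^{2.25})$. The cubic terms with at least two factors $z-v$ give $O_\theta(\ve^{2.15})$.

Consider the cubic terms with exactly one factor $z-v$. By Lemma \ref{res}(b) their output is not special. Those in which the two special frequencies cancel add up to $2in\gamma Iz_n$. In the rest, Lemma \ref{res} shows that $|n|\lesssim N$ and that one special frequency is not a pump. They give $O_\theta(\nu\ve^{1.9})$.

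Finally, the terms with three factors $v$ have special output, and by Lemma \ref{res}(b) they give the right side of \eqref{ode}. Here we use that the coefficients of $q^2$ at $\mu=\pm2$ equal $\av{q^2}+O(w^2)$.

\smallskip\noindent{\bf Step 3: conclusion.} The term $2in\gamma Iz_n$ only rotates $z_n$. Hence $\|z-v\|\preceq\nu\ve^{1.9}$. After a uniform change of size $O(N^{-c})$, the $v_j$ solve \eqref{ode} with an error $O_\theta(\ve^2)$ in $L^1_t$. Since $\nabla H=O_\theta(\ve^3)$, this gives \eqref{dH}.

It also shows that $\zeta$ solves \eqref{lin} with an error $O_\theta(\nu\zeta_*+\ve)$ in $L^1_t$. We integrate $\zeta_1,\zeta_2,\zeta_{\rm s}$ forward from $t_0$, and $\zeta_{\rm u}$ backward from $t_1$. Since $Z=\zeta_{\rm u}+O(\zeta_*^2+N^{-1/2})$, we obtain \eqref{zeta} with $\zeta_*$ in place of $y$. This forces $\zeta_*\lesssim y+O_\theta(\ve)$, which proves \eqref{zeta} and improves the hypothesis.
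\end{proof}

\section{Non-uniqueness for the Log-KdV Equation}

\subsection{The impulse of a packet}
We say that a smooth positive solution $u$ on $[0,T_k]$ \emph{passes stage $k$} with seed $\sigma$ if it enters that stage with seed $\sigma$ and
\[
\|u(0)-\vp_+^\sigma\|_2\le hN^{-10},\qquad y_k(u):=\max_{[t_0,T]}|Z|\le\nu^2.
\]
We first measure what such a solution leaves at low frequencies.

\begin{proposition}\label{impulse}
Let $u$ pass stage $k$, and let $y=y_k(u)$. Let $\psi=S(t)\psi^0$, where $\psi^0$ is a real trigonometric polynomial of degree at most $N^{1/4}$. Assume that $|\psi^0|\lesssim N^{-c}$, and that $|\psi_x|\lesssim1$ on $\T\times[0,T]$. Then
\[
|\av{U\psi}(T)|\preceq\ve^4w^4(\nu y^2+\ve).
\]
If moreover $y=\nu^2$, and $\psi_x\gtrsim1$ for $|x|+t^{1/3}\le wN^{\theta/10}$, then $\av{U\psi}(T)\succeq\ve^4w^4\nu^5$.
\end{proposition}
\begin{proof}
By \eqref{U}, $\frac d{dt}\av{U\psi}=\av{(aU+g(U))\psi_x}$. By \eqref{packet} and $\|D^0\|_1\lesssim1/N$,
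\[
\av{U\psi}(0)=-\int_0^T\av{F^\sigma\psi_x}\,dt+O(N^{-1-c}).
\]
Errors $O(N^{-1-c})$ are acceptable, since $\ve^5w^4=N^{-1-3\delta}$.

By \eqref{mass}, $\av{U^2}=2I(v^\sigma)+O(N^{-c})$ on $[0,T]$. As $|g(U)|\lesssim U^2$, the flux is $O(\log N)$ in $L^1$. Duhamel's formula and Bernstein's inequality then give $\|\Pi_{N^{0.3}}U\|_2\lesssim N^{-0.29}$. The frequencies of $a\psi_x$ above $N^{0.3}$ are negligible, so $\int_0^T\av{aU\psi_x}\,dt=O(N^{-1.03})$.

The contribution of $g(U)$ and $F^\sigma$ on $[0,t_0]$ is $O(N^{-2})$. On $[t_0,T]$ we replace $U$ by the slow approximation of $z$, at a cost $O(wTN^{-c})$. The functions $q^{j-1}\psi_x$ are localized, so Lemma \ref{aver}(iii) and Lemma \ref{res} apply. The quadratic term of $g$ gives $\frac\kappa2\av{q\psi_x}\av{U^2}$, which cancels the first term of $F^\sigma$. The cubic term gives nothing. In the quartic term, the special quadruples give $\kappa\av{q^3\psi_x}H(v,t)+O(w^2)$. Every other resonant quadruple contains at least two factors $z-v$. These and the terms of higher degree are $O_\theta(w\ve^5)$. Therefore
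\begin{equation}\label{imp}
\av{U\psi}(T)=\kappa\int_{t_0}^T\av{q^3\psi_x}\big(H(v,t)-H(v^\sigma,0)\big)\,dt+O_\theta(\ve^5w^4).
\end{equation}
The upper bound now follows from \eqref{zeta}, \eqref{dH} and $\Delta T\preceq\nu$.

Let $y=\nu^2$. On the subspace $\zeta_{\rm s}=0$ we have $\im(\bar\zeta_3\bar\zeta_4)=-|\zeta_{\rm u}|^2/(2\sqrt3)$. So \eqref{zeta} and \eqref{dH} give
\[
H(v,t)-H(v^\sigma,0)=\frac2{\sqrt3}\,\Delta A_1^2A_2^2\int_{t_0}^t|\zeta_{\rm u}|^2\,dt'+O_\theta(\ve^4\nu^6).
\]
The main term is nonnegative. Let $t_2=w^3\log N$. By \eqref{q}, $\tau(T)-\tau(t_2)\lesssim1$. Hence \eqref{zeta} gives $|\zeta_{\rm u}|\gtrsim\nu^2$ on $[t_2,T]$, and the main term is $\gtrsim\ve^4\nu^5$ for $t\ge2t_2$. Again by \eqref{q}, we have $\int_{2t_2}^{3t_2}\av{q^3}\,dt\succeq w^4$, while $q\lesssim N^{-100}$ outside the region where $\psi_x\gtrsim1$ was assumed. The lower bound follows from \eqref{imp}.
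\end{proof}

\subsection{The sensitivity of the signal}
Next we show that the signal responds to an impulse at the origin with the full gain $e^{\tau(t_1)}$. Let $u$ and $t_1$ be as in Proposition \ref{nonlin}, and let $\omega\in\mathbb C$, $|\omega|=1$. View $Z(t_1)$ as a function of $U(t_1)$. Let $\psi$ be the real solution on $[T_+,t_1]$ of the adjoint problem
\begin{equation}\label{adj}
\psi_t+\psi_{xxx}+f'(u)\psi_x=0,\qquad \av{Y\psi(t_1)}=\re\big(\omega\,dZ[Y]\big)\quad\text{for all real }Y.
\end{equation}
Then $\av{Y\psi}$ is constant in time for each solution $Y$ of \eqref{W}.

\begin{proposition}\label{adjoint}
Let $\Lambda=Ne^{\tau(t_1)}/A_1$. Then $\psi(T_+)/\Lambda=S(T_+)\psi^0+O(N^{-100})$ uniformly, where $\psi^0$ has degree at most $M$, $|\psi^0|\lesssim N^{-c}$, and $|\pa_xS(t)\psi^0|\lesssim1$ for all $t$. For one value of $\omega$, independent of $u$ and $t_1$, we have $\pa_xS(t)\psi^0\gtrsim1$ for $|x|+t^{1/3}\le N^{-1-\theta/2}$.
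\end{proposition}
\begin{proof}
The function $W=\psi_x$ solves \eqref{W}. We describe its special modes by the linear part of \eqref{coord}. At time $t_1$ it has only special modes, with $W_{p_j}=ip_j\,\pa\re(\omega Z)/\pa\bar U_{p_j}$. Up to a relative error $O_\theta(\nu)$, this is the value at $t_1$ of the function $W^0$ with coordinates
\[
\zeta_1=\zeta_2=0,\qquad(\zeta_3,\zeta_4)=\frac{ip_1p_2}{2E}\,e^{\tau(t_1)-\tau(t)}\,\big(\bar\omega,\ \omega e^{i\pi/3}\big).
\]
These satisfy $\zeta_{\rm u}=0$ and solve \eqref{lin}. Note that $\|W^0(t_1)\|\approx N/A_1$.

\smallskip\noindent{\bf Step 1: the averaged equation.} Fix $t\ge t_0$ and let $K(t)=\max_{[t,t_1]}\|W\|$. In this step we work on $[t,t_1]$ and divide $W$ by $K(t)$. Lemma \ref{energy}, applied to $\bar\ve W$, disposes of the frequencies above $M$. We have
\[
\dot W=-\pa_x\big[(a-\av a)W+g'(z)W+g''(z)DW+O(GD^2)\big].
\]
We argue as in Step 1 of Proposition \ref{nonlin}. Thus $W$ is regular, it is slow up to $O(N^{-c})$, and only the resonant terms of $g'(z)W$ and $g''(z)DW$ matter.

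In $g''(z)DW$, the output frequency equals that of $D$, by Lemma \ref{aver}(iv). The remaining frequencies then form a resonant tuple. So the terms of degree $0$ and $2$ in $z$ are absent, and those of degree at least $3$ are $O_\theta(\ve^{0.35})$ in $L^1_t$. The term of degree $1$ is, up to negligible errors, a constant multiple of $\av{q^2}\av{UW}D_x$.

We claim that $\av{UW}=O(N^{-c})$, so that this last term is $\simeq0$. At time $t_1$, before the division by $K(t)\gtrsim N$, we have $\av{UW}=-\re(\omega\,dZ[U_x])$. This is $O(1)$, because $|p_{j+2}-p_j|\le4$. Moreover
\[
\frac d{dt}\av{UW}=-h^{-1}\av{b_xg'(U)W}=O(w^{-1}),
\]
and the claim follows.

In $g'(z)W$, the terms of degree at least $3$ in $z$, and those containing $z-v$, are $O_\theta(\ve^{0.25})$ in $L^1_t$. The terms with two factors $v$ are sorted by Lemma \ref{res} as before. We conclude that
\[
\dot W\simeq\mathcal AW+R,\qquad\int\|R\|\,dt\preceq\nu.
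\]
Here $\mathcal A$ acts on the special modes by \eqref{lin}. It multiplies the other modes with $N^{1/2}\le|n|\le M$ by $2in\gamma I$, and it vanishes on the rest.

\smallskip\noindent{\bf Step 2: growth.} The propagator of $\mathcal A$ from $t'$ back to $t$ has norm $O(e^{\tau(t')-\tau(t)})$. Divide $[t_0,t_1]$ into $O(\log N)$ intervals on which $\tau$ increases by at most $1$. On each of them apply Step 1, with $t$ its left endpoint. Duhamel's formula gives
\[
\sup_te^{\tau(t)}\|W(t)-W^0(t)\|\preceq\nu\,\sup_te^{\tau(t)}\|W(t)\|.
\]
Hence $\|W\|\lesssim\Lambda$ and $\|W-W^0\|\preceq\nu\Lambda$ on $[t_0,t_1]$. By Step 1, the modes $|n|<N^{1/2}$ of $W$ have norm $O(N^{-c}\Lambda)$.

\smallskip\noindent{\bf Step 3: the initial layer.} On $[T_+,t_0]$, Lemma \ref{layer} and interpolation give $|\pa_x^jf'(u)|\lesssim M_2^j$ for $1\le j\le s-1$. Since $M_2t_0\le1$, the usual energy estimate preserves the bounds $\|W\|_2\lesssim\Lambda$ and $\|W\|_{H^{s-2}}\lesssim\bar\ve^{-1}M_2^{s-2}\Lambda$. As in Lemma \ref{layer}, $W$ therefore follows the Airy flow on this interval, up to an error of norm $O(N^{-1/3}\Lambda)$.

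Put $\psi^0=\Lambda^{-1}\Pi_MS(-T_+)\psi(T_+)$. The coefficients of $\Lambda\psi^0_x$ are those of $W(t_0)$, up to $O(N^{-1/3}\Lambda)$ in norm. So $\|\psi_x^0\|\lesssim1$, and $\psi^0-\av{\psi^0}=O(N^{-c})$. The mean is small too, since $\av\psi(t_1)=0$ and $|\av\psi'|\lesssim\Lambda\log N$. Finally,
\[
\psi^0_x(0)=\frac{p_1p_2A_1}{EN}\re\big(i\bar\omega(A_2-A_1e^{-i\pi/3})\big)+o(1),
\]
which is $\gtrsim1$ for a suitable $\omega$. The bound $\|\psi_x^0\|\lesssim1$ extends this to the stated region.
\end{proof}

\subsection{The cascade}
We now choose the seeds, by induction on $k\ge1$.

\begin{lemma}\label{seed}
There is a seed $\sigma_k$ such that $b_+^{\sigma_k}$ passes stage $k$ with $y_k\le\nu^{10}$.
\end{lemma}
\begin{proof}
Continue $b_+^\sigma$ beyond $T_+$. Let $t_\sigma$ be the first $t\in[t_0,T]$ at which
\[
\max_{[t_0,t]}|Z|-\nu^2\big(1-t/(2T)\big)\ge0,
\]
and let $t_\sigma=T$ if there is none. The solution exists up to $t_\sigma$, by Proposition \ref{nonlin}. The left side is strictly increasing in $t$, so $\sigma\mapsto Z(t_\sigma)$ is continuous. For $|\sigma|=2\nu^2$, Lemma \ref{layer} gives $t_\sigma=t_0$ and $Z(t_0)=\sigma+O(N^{-1/4})$. By degree theory, $Z(t_\sigma)=0$ for some seed $\sigma$. For this seed \eqref{zeta} gives $\max_{[t_0,t_\sigma]}|Z|\preceq\ve=\nu^{20}$. Hence $t_\sigma=T$.
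\end{proof}

We set $\vp_{k+1}=\vp_{k+1}^{\sigma_k}$ and $b_{k+1}=b_{k+1}^{\sigma_k}$. This completes the definition of the data.

\begin{proposition}\label{transfer}
Let $k\ge1$, and let $u$ pass stage $k+1$ with some seed. Then $u$ enters stage $k$ with seed $\sigma_k$, and $\|u(0)-\vp_{k+1}\|_2\le h_kN_k^{-10}$. Moreover:
\begin{itemize}
\item[(a)] if $y_{k+1}(u)\le\nu_{k+1}^3$, then $u$ passes stage $k$ and $y_k(u)\le\nu_k^3$;
\item[(b)] if $y_{k+1}(u)=\nu_{k+1}^2$, then $u$ does not pass stage $k$.
\end{itemize}
\end{proposition}
\begin{proof}
Write $u=b_++h_+U_+$ on $[0,T_+]$. We have $\|U_+(0)\|_2\lesssim1$, and Proposition \ref{nonlin} gives $\|U_+(T_+)\|_{H^s}\lesssim N^{10s+10}$. Since $h_+\approx hN^{-\theta m}$, the first assertions follow.

For $\lambda\in[0,1]$, let $u^\lambda$ be the solution which equals $b_++\lambda h_+U_+$ at time $T_+$. It enters stage $k$, and we call its signal $Z^\lambda$. Thus $u^1=u$ and $|Z^0|\le\nu^{10}$. Let $t_*\le T$ be the largest time such that $|Z^\lambda|\le\nu$ on $[t_0,t_*]$ for all $\lambda$. For $t_1\le t_*$, let $\psi$ solve \eqref{adj} along $u^\lambda$. Then
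\[
\re\big(\omega\,\pa_\lambda Z^\lambda(t_1)\big)=\frac{h_+}h\av{U_+\psi}(T_+).
\]
We have $M\le N_+^{1/4}$ and $w_+N_+^{\theta/10}\le N^{-1-\theta/2}$. So the function $\psi^0$ of Proposition \ref{adjoint} satisfies the assumptions of Proposition \ref{impulse} at stage $k+1$. With \eqref{gain} we obtain
\begin{equation}\label{upper}
|\pa_\lambda Z^\lambda(t_1)|\preceq e^{\tau(t_1)-\tau(T)}\,\nu_+^{-6}\big(\nu_+y_{k+1}(u)^2+\ve_+\big).
\end{equation}
In case (a) the right side is $\lesssim\nu_+\le\nu^4$. Hence $t_*=T$ and $y_k(u)\le\nu^3$.

In case (b), put $\Gamma=e^{\tau(t_*)-\tau(T)}/\nu_+$. We use \eqref{upper}, and then the lower bounds in the two propositions, which hold with the same $\omega$ for all $\lambda$. This gives
\[
\max_\lambda|Z^\lambda(t_*)-Z^0(t_*)|\preceq\Gamma\preceq|Z^1(t_*)-Z^0(t_*)|.
\]
If $t_*=T$, then $\Gamma=1/\nu_+$, which contradicts $|Z^1|\le\nu$. So $t_*<T$, and $|Z^\lambda(t_*)|=\nu$ for some $\lambda$. It follows that $|Z^1(t_*)|\succeq\nu$, and in particular $|Z^1(t_*)|>\nu^2$.
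\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1: finite cascades.} Fix $n\ge2$. Let $\sigma$ run along the segment from $\sigma_n$ to $2\nu_n^2$, and consider the solution with datum $\vp_{n+1}^\sigma$. Call $\sigma$ good if this solution passes the stages $n,\dots,1$ with $y_k<\nu_k^2$ for all $k$. This is an open condition. By Lemma \ref{seed} and Proposition \ref{transfer}(a), the point $\sigma_n$ is good and has $y_1\le\nu_1^3$. The other endpoint is not good.

Consider the first point that is not good. The bounds of Lemmas \ref{well} and \ref{layer} and of Proposition \ref{nonlin} are uniform in $\sigma$. So the corresponding solution still passes all stages, and $y_k=\nu_k^2$ for some $k$. By Proposition \ref{transfer}(b), $k=1$. Hence, by continuity, for every $y_*\in[\nu_1^3,\nu_1^2]$ there is a solution $u^{(n)}$ of this family which passes all stages and has $y_1(u^{(n)})=y_*$.

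\smallskip\noindent{\bf Step 2: the limit.} By \eqref{databd}, $h_k\le N_k^{-3s_k}$ for $k\ge1$. So \eqref{bb}, Lemma \ref{layer} and Proposition \ref{nonlin} give, for $1\le k\le n$ and any seed $\sigma$,
\[
\|b_{k+1}^\sigma-b_k\|_{H^{s_k}}\le N_k^{-1}\ \text{ on }[0,T_{k+1}],\qquad
\|u^{(n)}-b_k\|_{H^{s_k}}\le N_k^{-1}\ \text{ on }[T_{k+1},T_k].
\]
Thus, for each $k$, the sequence $u^{(n)}$ is bounded in $H^{s_k}$ on $[0,T_k]$. On $[T_k,T_1]$ it is bounded in $C^1$ and bounded away from zero, so the $H^{s_k}$ bound extends to $[0,T_1]$. The time derivatives are bounded in $H^{-2}$. Since $s_k\to\infty$, a subsequence converges in $C([0,T_1];H^j)$ for every $j$.

The limit $u$ solves \eqref{eq}, is positive and smooth for $t>0$, and has $y_1(u)=y_*$. Its datum $u_0=\lim\vp_n$ does not depend on $y_*$. The quantities \eqref{cons} are conserved for $t>0$, and they are continuous at $t=0$. Since $u\ge0$, we have $u_x^2\le2\|u_{xx}\|_\infty u$. So $f(u)_x$ is continuous, and $u$ is classical up to $t=0$.

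Different values of $y_*$ give different solutions. By Proposition \ref{ws}, used in both time directions, they differ at every $t\in(0,T_1]$. We take $T_*=T_1$ and parametrize $y_*$ by $\alpha\in[0,1]$.

\smallskip\noindent{\bf Step 3: the datum.} We have $u_0(0)=\lim h_n=0$. For fixed $x\ne0$ and large $k$, $V_k(x)=1$ and $|\vp_{k+1}(x)/\vp_k(x)-1|\le\ve_k^{1/4}$. Hence $u_0(x)>0$. Finally,
\[
\|u_0-u_*\|_{H^1}\lesssim w_0^4N_0^{1/2}+\sum_{k\ge1}N_k^{-1},
\]
which tends to zero as $N_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The function $\tilde b(x,t)=b_1(-x,-t)$ solves \eqref{eq} on $[-T_1,0]$. By Lemma \ref{well}, $\tilde b(-T_1)\gtrsim h_0$ and $\int\|\tilde b_x/\tilde b\|_\infty\,dt\le1$. The construction used $\vp_0$ only through the bounds \eqref{databd}. We may therefore restart it with $(\tilde b(0),N_1)$ in place of $(\vp_0,N_0)$. This gives a datum $u_0$ with a continuum of solutions, and $\|u_0-\tilde b(0)\|_{H^1}\lesssim h_1N_1$.

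Let $\tilde u$ be a weak solution with $\tilde u(0)=u_0$, given by \cite[Theorem 2.1]{NPC}. Both $\tilde u$ and $\tilde b$ are $O(1)$ in $H^1$. By Proposition \ref{ws} and interpolation, $\|(\tilde u-\tilde b)(-T_1)\|_\infty\lesssim(h_1N_1)^{1/2}=o(h_0)$. So $\tilde u(-T_1)$ is strictly positive. Starting from this datum, we follow $\tilde u$ up to $u_0$, then any of the solutions issued from $u_0$, and then any global weak solution.
\end{proof}

\begin{remark}
Theorem \ref{main} does not contradict the stability results of \cite{NPC}, which concern neighborhoods of waves without zeros. It applies to the waves at the boundary of the positive families, whose minimum is zero. Uniqueness fails in every $H^1$-neighborhood of such a wave.
\end{remark}

\end{document}
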